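\documentclass[a4paper,11pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label={\upshape(\roman*)}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\eb}{\bar e}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Fr}{Fr}

\title[Quasi-geodesic homeomorphisms and pseudo-Anosov flows]{Pseudo-Anosov flows from quasi-geodesic homeomorphisms of hyperbolic 3-manifolds}
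\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every quasi-geodesic homeomorphism of a closed hyperbolic 3-manifold determines a quasi-geodesic pseudo-Anosov flow. On a compact invariant set, the homeomorphism is semiconjugate to a variable-time map of this flow. The flow does not change when the homeomorphism is deformed through quasi-geodesic homeomorphisms. This extends the theorem of Frankel and Landry from flows to discrete time and answers two questions raised by Gomes, Martinchich and Potrie. The proof is homological and does not use the case of flows, of which it gives a new proof.
\end{abstract}

\maketitle

\section{Introduction}

A surface homeomorphism homotopic to a pseudo-Anosov map contains all the dynamics of that map: by Handel's theorem \cite{Ha}, it is semiconjugate to it on a closed invariant set. On a closed hyperbolic 3-manifold $M$ the homotopy class cannot supply such a model, because every homeomorphism has an iterate homotopic to the identity. A model has to come instead from the way orbits travel in the universal cover.

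Let $f\colon M\to M$ be a homeomorphism homotopic to the identity, and let $F$ be its \emph{good lift}, the unique lift to $\mathbb H^3$ that commutes with the deck group. Following Gomes, Martinchich and Potrie \cite{GMP}, we call $f$ \emph{quasi-geodesic} if there is $\lambda>1$ such that
\begin{equation}\label{eq:QG}
d(F^nx,x)\ \ge\ \lambda^{-1}n-\lambda\qquad\text{for all }x\in\mathbb H^3,\ n>0 .
\end{equation}
A flow is quasi-geodesic if its time-one map is.

For flows there is a well developed theory. Calegari \cite{Cal} attached to a quasi-geodesic flow an action of $\pi_1(M)$ on a circle. Frankel obtained sphere-filling curves and closed orbits \cite{Fr1,Fr2}. Frankel and Landry \cite{FL} then proved Calegari's conjecture: on a closed invariant set, every quasi-geodesic flow is orbit semiconjugate to a quasi-geodesic pseudo-Anosov flow. In a related direction, Calegari and Loukidou \cite{CL} obtain pseudo-Anosov flows without perfect fits from uniform quasimorphisms.

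Much less was known for homeomorphisms. By \cite[Theorem A]{GMP}, a quasi-geodesic homeomorphism has positive entropy and infinitely many disjoint compact invariant sets. A pseudo-Anosov model is obtained in \cite[Theorem C]{GMP} when the orbits escape across a uniform $\R$-covered foliation, and there the flow is provided in advance by the foliation. The general case is left open in \cite[\S3.3 and \S3.1]{GMP}:

\begin{question}\label{q:main}
Does every quasi-geodesic homeomorphism have a pseudo-Anosov flow as the core of its dynamics? Does this core stay the same when the homeomorphism varies continuously?
\end{question}

We answer both parts affirmatively. Pseudo-Anosov flows are understood in the topological sense, see \cite[\S1.1]{BM}.

\begin{thmintro}\label{thmA}
Let $f$ be a quasi-geodesic homeomorphism of a closed hyperbolic 3-manifold $M$. There are a quasi-geodesic pseudo-Anosov flow $\phi=\phi^f$ on $M$, a compact $f$-invariant set $Y\subset M$, a continuous function $\tau\colon Y\to(0,\infty)$ and a continuous surjection $h\colon Y\to M$ homotopic to the inclusion, such that
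\[
h(f(x))=\phi_{\tau(x)}(h(x))\qquad\text{for all }x\in Y.
\]
Moreover, in the universal cover, the preimage of each orbit of the flow contains a closed connected set which is mapped onto that orbit.
\end{thmintro}

The construction determines $\phi^f$ up to conjugacy by a homeomorphism homotopic to the identity.

\begin{thmintro}\label{thmB}
Let $M$ be a closed hyperbolic 3-manifold.
\begin{enumerate}
\item The quasi-geodesic homeomorphisms form a $C^0$-open set, on which $f\mapsto\phi^f$ is locally constant.
\item If $f$ is the time-one map of a quasi-geodesic pseudo-Anosov flow $\psi$, then $\phi^f$ is orbit equivalent to $\psi$ by a homeomorphism homotopic to the identity.
\end{enumerate}
\end{thmintro}

So every quasi-geodesic pseudo-Anosov flow occurs as a model, and two of them that can be joined through quasi-geodesic flows, or merely through quasi-geodesic homeomorphisms, are orbit equivalent. Uniqueness is not addressed in \cite{FL}; we return to it in \S\ref{s:problems}.

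\begin{corintro}\label{corC}
A closed hyperbolic 3-manifold admits a quasi-geodesic homeomorphism if and only if it admits a quasi-geodesic pseudo-Anosov flow. In particular, the Weeks manifold admits none. Every quasi-geodesic homeomorphism has uncountably many disjoint compact invariant sets of topological dimension at least one.
\end{corintro}

The theory of quasi-geodesic flows rests on the fact that the lifted orbits form a plane. For a homeomorphism they form an open 3-manifold, and an orbit can jump across any surface. There is then no evident reason why the points with a given endpoint at infinity should form a set of codimension one, or why such sets should be cyclically ordered. Our main new tool is a homological vanishing statement for these sets (Proposition \ref{p:key}). From it we produce two trees, a circle in their product, and a plane bounded by this circle. That plane is the orbit space of $\phi^f$.

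Section \ref{s:prelim} states these intermediate results. The vanishing statement is proved in \S\ref{s:homology}, the trees are studied in \S\ref{s:trees}, and the circle and the plane in \S\ref{s:circle}. Theorems \ref{thmA} and \ref{thmB} are proved in \S\ref{s:A} and \S\ref{s:B}. Section \ref{s:problems} contains the proof of Corollary \ref{corC} and some problems.

\section{Precise statement of results and preliminaries}\label{s:prelim}

Write $M=X/\Gamma$, where $X$ is the Poincar\'e ball, and put $S=\partial X$. We denote the hyperbolic distance by $d$, the Euclidean distance by $|x-y|$, and geodesic segments by $[x,y]$. Diameters in $S$ are Euclidean. Throughout, $f$ is quasi-geodesic and $F$ is its good lift.

\subsection{Endpoints}
By the Morse lemma there is $R\ge1$ such that $d(x,Fx)\le R$ and the orbit of each $x\in X$ is within Hausdorff distance $R$ of a geodesic, running from $e^-(x)$ to $e^+(x)$. The maps $e^\pm\colon X\to S$ are continuous, $F$-invariant and $\Gamma$-equivariant \cite[\S3.1]{GMP}. Put $\delta(x)=|e^+(x)-e^-(x)|>0$. The following facts come from \eqref{eq:QG} and elementary hyperbolic geometry.
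\begin{enumerate}[label=(E\arabic*)]
\item $F^{\pm n}\to e^\pm$ uniformly on compact sets, in the Euclidean metric. Hence $F$ generates a free proper action, and $N=X/F$ is a noncompact 3-manifold with the homotopy type of a circle.
\item There is $\kappa>0$ such that $|x-e^\pm(x)|\le\kappa\,\delta(x)$ for all $x$.
\item For each $\eps>0$ the set $\{\delta\ge\eps\}$ is compact in $N$.
\item Every half-space contains a full orbit.
\end{enumerate}
For (E4), move a given orbit by a high power of a suitable element of $\Gamma$.

The next lemma adapts an argument of Calegari \cite{Cal}.

\begin{lemma}\label{l:max}
No fiber of $e^\pm\colon N\to S$ has a nonempty compact relatively open subset.
\end{lemma}

\begin{proof}
Suppose $L$ is such a subset of $(e^-)^{-1}(q)$; the case of $e^+$ is symmetric. Since $e^+\ne q$ on $L$, there is a relatively compact open set $B\supset L$ with $q\notin e^+(\overline B)\cup e^-(\partial B)$. By (E1), the preimage of $\partial B$ in $X$ misses a small half-space $U$ around $q$, which we take with closure disjoint from $e^+(\overline B)$. The preimage of $B$ meets $U$, so it contains $U$. This contradicts (E4).
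\end{proof}

\subsection{The trees, the circle and the plane}
Define continuous pseudometrics on $X$ by
\[
\rho^\pm(x,y)=\inf\{\diam e^\pm(\alpha):\ \alpha\text{ a path from $x$ to $y$}\}.
\]
Let $T^\pm$ be the completion of the associated metric space and $\pi^\pm\colon X\to T^\pm$ the natural map. Then $e^\pm=\eb^\pm\circ\pi^\pm$ for a $1$-Lipschitz map $\eb^\pm\colon T^\pm\to S$. The group $\Gamma$ acts on $T^\pm$ by bi-Lipschitz maps, and $F$ acts by an isometry which commutes with $\Gamma$ and preserves $\eb^\pm$. Recall that a \emph{dendrite} is a locally connected metric continuum containing no simple closed curve.

\begin{theorem}\label{t:trees}
The spaces $T^\pm$ are dendrites, and $F$ acts trivially on them.
\end{theorem}

Give $T^-\times T^+$ the maximum metric. The functions $\eb^\pm$ and $\delta=|\eb^+-\eb^-|$ are defined on this product. By Theorem \ref{t:trees}, the map $\Pi=(\pi^-,\pi^+)$ descends to $N$. Put
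\[
C=\overline{\Pi(X)}\cap\{\delta=0\}.
\]
By (E3), $\overline{\Pi(X)}=\Pi(X)\sqcup C$, and $C$ is the set of limits of $\Pi$ at infinity in $N$. By (E4), the map $\eb^+=\eb^-\colon C\to S$ is onto.

\begin{theorem}\label{t:circle}
The set $C$ is a circle.
\end{theorem}

Let $C^-_b$ and $C^+_a$ denote the fibers of $C$ over $b\in T^-$ and $a\in T^+$. Two subsets of $C$ are \emph{linked} if there are four distinct points, in cyclic order, lying alternately in one and in the other. Consider the $\Gamma$-invariant set
\[
P=\{(b,a)\in (T^-\times T^+)\setminus C:\ C^-_b\text{ and }C^+_a\text{ are linked}\}.
\]

\begin{theorem}\label{t:plane}
The set $P$ is a plane contained in $\Pi(X)$, and $P\cup C$ is compact. For each $z\in P$, the set $\Pi^{-1}(z)\subset X$ contains a closed connected set which accumulates on both $\eb^-(z)$ and $\eb^+(z)$.
\end{theorem}

Looking for a plane in a product of trees is in the spirit of Fathi's approach to Handel's theorem \cite{Fa} and of Guirardel's core \cite{Gu}. In those works the trees are given at the outset.

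\subsection{Results that we quote}
Besides standard algebraic and PL topology, we use the following.
\begin{enumerate}[label=(Q\arabic*)]
\item A nondegenerate metric continuum which is separated by each pair of its points is a circle \cite[Chapter IX]{Na}.
\item The quotient of $S^2$ by a nontrivial upper semicontinuous decomposition into nonseparating continua is a 2-sphere \cite{Mo}.
\item A homotopy equivalence from a closed irreducible 3-manifold to a closed hyperbolic 3-manifold is homotopic to a homeomorphism \cite{GMT}.
\item An expansive continuous flow without fixed points on a closed 3-manifold is pseudo-Anosov \cite{IM,Pa}; see also \cite[Theorem 1.1.18]{BM}.
\end{enumerate}
Here $\phi$ is \emph{expansive} if for each $\eps>0$ there is $\eta>0$ with the following property. If $d(\phi_tx,\phi_{s(t)}y)<\eta$ for all $t$, where $s\colon\R\to\R$ is continuous and $s(0)=0$, then $y=\phi_tx$ for some $|t|<\eps$.

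\section{Homology of the stable and unstable sets}\label{s:homology}

For an open set $V\subset S$, define the open $F$-invariant sets
\[
X^\pm(V)=(e^\pm)^{-1}(V),\qquad X^\cap(V)=X^+(V)\cap X^-(V),\qquad X^\cup(V)=X^+(V)\cup X^-(V).
\]
A \emph{ladder} is an increasing sequence $(U_i)_{i\in\Z}$ of open half-spaces whose boundary planes are orthogonal to one geodesic and spaced $2R$ apart. Let $V_i\subset S$ be the open disc at infinity of $U_i$. By the choice of $R$,
\begin{equation}\label{eq:ladder}
X^\cap(V_i)\subset U_{i+1},\qquad F^{\pm1}U_i\subset U_{i+1},\qquad U_i\subset X^\cup(V_{i+1}).
\end{equation}
The opposite open half-spaces $U_i^*$, with discs $V_i^*$, form a ladder in the reverse order.

For $x,y\in X$ and $n\in\Z$ consider the path from $x$ to $y$ that is straight at time $n$:
\[
\beta_n(x,y)=F^{-n}[F^nx,F^ny].
\]
All homotopies of paths below fix the endpoints.

\begin{lemma}\label{l:straight}
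If $F^kx,F^ky\in U_i$ for $m\le k\le n$, then $\beta_m(x,y)$ and $\beta_n(x,y)$ are homotopic in $\bigcup_{k\in\Z}F^kU_{i+1}$.
\end{lemma}

\begin{proof}
For $m\le k<n$, both $F^k\beta_k(x,y)$ and $F^k\beta_{k+1}(x,y)$ lie in the convex set $U_{i+1}$.
\end{proof}

\begin{prop}\label{p:key}
For every ladder the following hold, with integer coefficients.
\begin{enumerate}
\item If two points are joined by a path in $X^+(V_0)$ and by a path in $X^-(V_0)$, then they are joined by a path in $X^\cap(V_3)$.
\item Every $1$-cycle in $X^\cap(V_0)$ bounds in $X^\cap(V_4)$.
\item Every $1$-cycle in $X^\pm(V_0)$ bounds in $X^\pm(V_5)$.
\end{enumerate}
\end{prop}

\begin{proof}
(i) Let $\alpha^\pm\subset X^\pm(V_0)$ be the two paths from $x$ to $y$. The orbits of $x$ and $y$ lie in $U_1$. For large $n$ we have $F^{\pm n}\alpha^\pm\subset U_1$, so $\alpha^\pm$ is homotopic to $\beta_{\pm n}(x,y)$ in $F^{\mp n}U_1$. By Lemma \ref{l:straight}, the paths $\alpha^+$ and $\alpha^-$ are homotopic in $\bigcup F^kU_2\subset X^\cup(V_3)$. The Mayer--Vietoris map $H_1(X^\cup(V_3))\to H_0(X^\cap(V_3))$ sends $[\alpha^+-\alpha^-]=0$ to $[y]-[x]$, which therefore vanishes.

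\smallskip
(ii) Let $\zeta$ be a PL cycle in $X^\cap(V_0)$. All its iterates lie in $U_1$, so $\zeta$ misses $O=\bigcup F^kU_1^*$. Choose a PL $2$-chain $D$ in $U_1$ with $\partial D=\zeta$. We will correct $D$ by a boundary so that it misses the closed set $Z=X\setminus X^\cap(V_4)$. Put
\[
W=X^\cup(V_3^*)\supset Z,\qquad W_0=X^\cap(V_3^*)\subset U_2^*.
\]
The set $W_0$ is nonempty by (E4).

Let $x\in W_0$ and $y\in W$. Call $\beta_n(x,y)$ \emph{admissible} if either $e^+(y)\in V_3^*$ and $F^ky\in U_2^*$ for all $k\ge n$, or $e^-(y)\in V_3^*$ and $F^ky\in U_2^*$ for all $k\le n$. By (E1) such an $n$ exists, and one $n$ serves for a whole neighborhood of $y$. Powers of $F$ carry admissible paths to admissible paths. If both alternatives occur for $y$, then $y\in W_0$ and every $n$ is admissible. So Lemma \ref{l:straight}, for the reverse ladder, shows that all admissible paths from $x$ to $y$ are homotopic in $O$. As $O$ misses $\partial D$, the intersection number
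\[
\nu(y)=\beta_n(x,y)\cdot D,\qquad y\in W\setminus|D|,
\]
does not depend on the admissible $n$. It has three further properties.

First, $\nu=0$ on $W_0$, because there $\beta_0(x,y)\subset U_2^*$ misses $D$. It follows that $\nu$ does not depend on $x$: for $x'\in W_0$, the path $\beta_n(x,y)$ is homotopic in $F^{-n}U_2^*$ to $\beta_n(x,x')$ followed by $\beta_n(x',y)$.

Second, for a path $\alpha$ in $W$ from $y$ to $y'$, in general position with respect to $D$,
\begin{equation}\label{eq:jump}
\nu(y')-\nu(y)=\alpha\cdot D .
\end{equation}
Indeed, after subdividing $\alpha$ we may assume that one $n$ is admissible all along it. Then $\beta_n(x,y)$, $\alpha$ and $\beta_n(x,y')$ form a loop in the contractible set $F^{-n}U_2^*\subset O$.

Third, $\nu$ vanishes on $Z$ outside a compact set. A point of the closed set $Z\setminus W_0$ has one endpoint in $\overline{V_3}$ and the other outside $V_4$. By (E3), $Z\setminus W_0=\bigcup F^kL$ with $L$ compact. Admissible paths from a fixed $x$ to the points of $L$ can be chosen inside one compact set $L'$. For large $|k|$ the set $F^kL'$ misses $D$. Computing $\nu$ from the base point $F^kx$, we get $\nu=0$ on $F^kL$.

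Now triangulate $X$ so that $D$ is simplicial and every tetrahedron meeting $Z$ lies in $W$. On the interior of such a tetrahedron $\Delta$ the function $\nu$ has a constant value $\nu(\Delta)$, which is zero with finitely many exceptions. Let $Q=\sum\nu(\Delta)\Delta$, summed over these tetrahedra with coherent orientations. If a triangle meets $Z$, so do both adjacent tetrahedra. By \eqref{eq:jump}, for the appropriate orientation of $X$, every such triangle has the same coefficient in $\partial Q$ as in $D$. So $D-\partial Q$ misses $Z$ and has boundary $\zeta$.

\smallskip
(iii) Let $\zeta$ be a cycle in $X^+(V_0)$. For large $n$, the cycle $F^n\zeta$ lies in $U_0$ and bounds there. By \eqref{eq:ladder} and invariance, $\zeta$ bounds in $X^\cup(V_1)$. By Mayer--Vietoris, it is homologous in $X^+(V_1)$ to a cycle in $X^\cap(V_1)$. That cycle bounds in $X^\cap(V_5)$ by (ii). The case of $X^-$ is symmetric.
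\end{proof}

Given $p\in S$, any compact subset of $S\setminus\{p\}$ lies in the disc $V_0$ of a ladder with $p\notin V_5$. So (iii) gives
\begin{equation}\label{eq:nowinding}
H_2\big(X,X^\pm(S\setminus\{p\})\big)\cong H_1\big(X^\pm(S\setminus\{p\})\big)=0 .
\end{equation}

\section{The trees}\label{s:trees}

We prove Theorem \ref{t:trees} for $T=T^+$, and drop the sign from $\pi^+$, $\rho^+$ and $\eb^+$. The case of $T^-$ follows on replacing $f$ by $f^{-1}$.

\subsection{Absence of loops}
Points of $\pi(X)$ at distance less than $r$ are joined by the projection of a path of $X$, with diameter less than $r$. Since $\pi(X)$ is dense, concatenating such paths gives two facts.
\begin{itemize}
\item Any $a,b\in T$ are joined by paths of diameter arbitrarily close to $\rho(a,b)$.
\item Every path or loop in $T$ is a uniform limit of projections of paths or loops of $X$.
\end{itemize}
Consequently every path $\omega$ in $T$ satisfies
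\begin{equation}\label{eq:diam}
\diam\omega=\diam\eb(\omega),
\end{equation}
since this holds for projected paths by the definition of $\rho$.

The principle behind the next lemma is that a map without winding factors through a tree; compare \cite{Zu}.

\begin{lemma}
The space $T$ contains no simple closed curve.
\end{lemma}

\begin{proof}
Otherwise, divide such a curve into four arcs, approximate it by a projected loop, and fill this loop in $X$. We get $u\colon[0,1]^2\to X$ and $\eps>0$ such that the $\pi u$-images of opposite sides are more than $3\eps$ apart. Put $v=e^+\circ u$. Every path joining opposite sides of the square then has $v$-image of diameter greater than $3\eps$.

Triangulate $S$ with mesh less than $\eps$. For each open triangle $\Delta$ choose $p\in\Delta$ and a compact PL subsurface $\Sigma\subset v^{-1}(\Delta)$ which is a neighborhood of $v^{-1}(p)$ in the square. Let $\Fr\Sigma$ be its frontier in the square. The obstruction to extending $v|_{\Fr\Sigma}$ to a map $\Sigma\to\Delta\setminus\{p\}$ lies in $H^2(\Sigma,\Fr\Sigma)$. It is given by the degrees of $v$ over $p$ on the components of $\Sigma$ whose whole boundary lies in $\Fr\Sigma$. These degrees vanish by \eqref{eq:nowinding}. Replace $v$ on each $\Sigma$ by such an extension and project radially from the points $p$. This gives a map $v'$ into the $1$-skeleton with $|v-v'|<\eps$.

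Cover the $1$-skeleton by open sets of diameter less than $\eps$, no three of which meet. The components of their preimages under $v'$ form an open cover of the square of multiplicity at most two. No member meets two opposite sides, as its $v$-image has diameter at most $3\eps$. This contradicts Lebesgue's covering theorem.
\end{proof}

So any $a,b\in T$ are joined by a unique arc $[a,b]$, which is contained in every path from $a$ to $b$, and
\[
\rho(a,b)=\diam[a,b]=\diam\eb([a,b]).
\]
A \emph{subtree} is a nonempty subset that contains the arc between any two of its points. If $T_0$ is a closed subtree, let $r(a)$ be the first point of $T_0$ on any arc from $a$ to $T_0$. This retraction $r$ is locally constant outside $T_0$.

\subsection{The action on the tree}

\begin{lemma}\label{l:minimal}
The only closed subtree invariant under $\Gamma$ and $F$ is $T$.
\end{lemma}

\begin{proof}
Suppose $T_0\neq T$ is such a subtree, with retraction $r$. For $x\in X$ let $J(x)=\eb([\pi x,r\pi x])$. This compact subset of $S$ is $F$-invariant and $\Gamma$-equivariant as a function of $x$. It is also continuous in $x$, because
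\begin{equation}\label{eq:J}
J(x)\subset J(y)\cup\eb([\pi x,\pi y]).
\end{equation}
Hence $\cA=\{x: e^-(x)\in J(x)\}$ is closed and invariant under $\Gamma$ and $F$. It misses $\pi^{-1}(T_0)$, where $J(x)=\{e^+(x)\}$.

We check that $\cA\ne\emptyset$. Take $x$ with $\pi x\notin T_0$, and $s\in J(x)\setminus\{e^+(x)\}$. Seen from $F^nx$, the angle between $s$ and $e^-(x)$ tends to $0$ as $n\to+\infty$. Choose $\gamma_n\in\Gamma$ so that $\gamma_nF^nx\to y$ along a subsequence. The points $\gamma_ns\in J(\gamma_nF^nx)$ then tend to $e^-(y)$, so $y\in\cA$.

The map $p=\eb\circ r\circ\pi$ is locally constant on $\cA$, $F$-invariant and $\Gamma$-equivariant. Let
\[
L=\{x\in\cA:\ p(x)=p(y),\ e^-(x)=e^-(y)\}.
\]
This set is closed and $F$-invariant. It is open in the fiber of $e^-$ through $y$. Indeed, if $x\in L$ and $x'$ is a nearby point of that fiber, then $\eb([\pi x,\pi x'])$ is close to $e^+(x)$ and misses $e^-(x)$, so $x'\in\cA$ by \eqref{eq:J}.

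Let $K$ be compact with $\Gamma K=X$. The map $p$ takes finitely many values on $\cA\cap K$. So $L$ is contained in finitely many sets $\Gamma_0\gamma K$, where $\Gamma_0$ is the stabilizer of $p(y)\in S$. As $\Gamma_0$ is trivial or cyclic, $L$ lies in a bounded neighborhood of a geodesic. Every orbit in $L$ then joins the two ends of this geodesic, so $\delta$ is constant on $L$. By (E3), $L/F$ is compact, which contradicts Lemma \ref{l:max}.
\end{proof}

\begin{lemma}\label{l:trivial}
The map $F$ acts trivially on $T$.
\end{lemma}

\begin{proof}
An isometry of a metric arc that fixes its endpoints is the identity, since each orbit is monotone and hence convergent. So the fixed set of $F$ is either empty or a closed invariant subtree. By Lemma \ref{l:minimal} it suffices to find one fixed point.

Suppose there is none. Take $x\in X$, put $a=\pi x$, and let $b$ be the center of the tripod spanned by $F^{-1}a,a,Fa$. Both $b$ and $Fb$ lie on $[a,Fa]$, and $F$ maps $[a,b]$ into $[a,Fa]$. By the intermediate value theorem, $Fb$ comes strictly after $b$. Since $Fb\in[a,F^2a]$, the arcs $[b,Fb]\subset[a,Fb]$ and $[Fb,F^2b]\subset[Fb,F^2a]$ meet only at $Fb$. Therefore the path through
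\[
F^{-n}a,\ F^{-n}b,\ F^{-n+1}b,\ \dots,\ F^nb,\ F^na
\]
never backtracks, and it is the arc $[F^{-n}a,F^na]$.

As $\eb$ is nonconstant on $[b,Fb]$, we can choose $m\in[b,Fb]$ with $\eb(m)\ne e^\pm(x)$. The points $F^jm$ lie in order on the arcs above, so their mutual distances are at least $\rho(m,Fm)>0$. Hence, with $Z=\pi^{-1}(m)$, each compact subset of $X$ meets only finitely many of the sets $F^jZ$. By (E3), $Z\cap\{\delta\ge\eps\}$ is compact for each $\eps>0$. By (E2), $Z$ can accumulate on $S$ only at $\eb(m)$. So for large $n$ the points $F^{-n}x$ and $F^nx$ are joined by a path which runs close to $S$ and misses $Z$. Its projection joins $F^{-n}a$ to $F^na$ and avoids $m$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:trees}]
It remains to show that the complete space $T$ is totally bounded. Given $\eps>0$, choose a compact path-connected set $K\subset N$ containing $\{\delta\ge\eps\}$. By Lemma \ref{l:trivial}, $T_0=\pi(K)$ is well defined. It is a compact subtree; let $r$ be its retraction. It suffices to show that $\rho(a,ra)\le4\kappa\eps$ for every $a=\pi x$.

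If not, the connected set $\eb([a,ra])$ is not covered by the closed balls of radius $\kappa\eps$ about $\eb(a)$ and $\eb(ra)$. Choose $m\in[a,ra]$ with $\eb(m)$ outside both. As $m\notin T_0$, we have $\delta<\eps$ on $\pi^{-1}(m)$. By (E2), this set lies in the closed Euclidean ball $B$ of radius $\kappa\eps$ about $\eb(m)$. Write $ra=\pi y$. For large $n$, both $F^nx$ and $F^ny$ lie in the connected open set $X\setminus B$. A path between them in this set projects to a path from $a$ to $ra$ that avoids $m$, a contradiction.
\end{proof}

\section{The circle and the plane}\label{s:circle}

\subsection{Bands}
For a point $\xi$ of $T^-$, $T^+$ or $T^-\times T^+$, let $X_\eps(\xi)\subset X$ and $N_\eps(\xi)\subset N$ be the preimages of the open $\eps$-ball about $\xi$. A \emph{core loop} is a loop in $N$ that represents the generator $F$ of $\pi_1(N)$.

\begin{lemma}\label{l:local}
Let $\xi$ be a point of $T^-$, $T^+$ or $C$. For every $\eps>0$ the set $N_\eps(\xi)$ contains a core loop. Moreover there is $\eps'>0$ such that any two points of $N_{\eps'}(\xi)$ are joined in $N_\eps(\xi)$, and any two core loops of $N_{\eps'}(\xi)$ are homologous in $N_\eps(\xi)$.
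\end{lemma}

\begin{proof}
Let $p\in S$ be the image of $\xi$. Choose a ladder with $p\in V_0$ and $\diam V_5<\eps/2$. Take $\eps'<\eps/2$ so that $V_0$ contains the $3\eps'$-ball about $p$ in $S$. Let $\Omega$ be $X^-(V_5)$, $X^+(V_5)$ or $X^\cap(V_5)$, according to the three cases. By the definition of $\rho^\pm$, together with Proposition \ref{p:key}(i) when $\xi\in C$, the nonempty set $X_{\eps'}(\xi)$ lies in a single component of $\Omega$. This component is contained in $X_\eps(\xi)$. By Proposition \ref{p:key}(ii) and (iii), every $1$-cycle of $X_{\eps'}(\xi)$ bounds in it. So $X_{\eps'}(\xi)\to X_\eps(\xi)$ is zero on $\widetilde H_0$ and on $H_1$.

This gives the statement about points, and joining $x$ to $Fx$ gives a core loop. Finally, lift two core loops to paths $\alpha$ from $x$ to $Fx$ and $\alpha'$ from $x'$ to $Fx'$. If they lie in $X_{\eps''}(\xi)$, with $\eps''=(\eps')'$, we can join $x$ to $x'$ by a path $\beta$ in $X_{\eps'}(\xi)$. The cycle $\alpha+F\beta-\alpha'-\beta$ bounds in $X_\eps(\xi)$ and projects to the difference of the two loops. Replace $\eps'$ by $\eps''$.
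\end{proof}

In the rest of this section, chains have coefficients in $\Z/2$. We use a triangulation of $N$ for which $\diam\Pi(\Delta)\to0$ as the simplex $\Delta$ leaves every compact set. By subdividing, all these diameters can also be made as small as we wish.

Let $c\ne c'$ be points of $C$. A \emph{band} from $c$ to $c'$ is a locally finite $2$-cycle $A=\sum_{k\in\Z}A_k$, where the $A_k$ are finite simplicial chains such that
\begin{itemize}
\item $\partial A_k=\ell_k+\ell_{k+1}$, with each $\ell_k$ nonzero in $H_1(N;\Z/2)$;
\item $\Pi(|A_k|)$ tends to $c$ as $k\to-\infty$ and to $c'$ as $k\to+\infty$.
\end{itemize}
Bands exist. Take core loops tending to $c$ and to $c'$, and use Lemma \ref{l:local} to join consecutive ones by chains tending to the same point. Join the two sequences by one further chain, and apply simplicial approximation. If $c,c'\in C^\pm_a$, then Lemma \ref{l:local} at $a$ also controls the middle chain. In that case, for any $\eps>0$ and any fine enough triangulation, \emph{the band can be chosen in $N_\eps(a)$}.

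\begin{lemma}\label{l:separate}
A band $A$ from $c$ to $c'$ is the boundary of a locally finite simplicial $3$-chain $Q$. For each $\xi\in C\setminus\{c,c'\}$ and small $\eps$, the indicator function of $|Q|$ has a constant value $\chi(\xi)$ on $N_\eps(\xi)$. The function $\chi$ is locally constant on $C\setminus\{c,c'\}$ and takes both values.
\end{lemma}

\begin{proof}
For $\xi\in C\setminus\{c,c'\}$ and small $\eps$, the set $N_\eps(\xi)$ misses $|A|$. Such $\xi$ exist because $C$ maps onto $S$. So $A$ misses a core loop, and its Poincar\'e dual in $H^1(N;\Z/2)$ vanishes. Thus $A=\partial Q$. The frontier of $|Q|$ is $|A|$, so by Lemma \ref{l:local} the function $\chi$ is well defined and locally constant.

Suppose $\chi$ is constant. Replacing $Q$ by its complement if needed, we have $\chi=0$. Then $\Pi(|Q|)$ accumulates on $C$ only at $c$ and $c'$. We can therefore write $Q=Q_-+Q_+$, where $Q_-$ accumulates only at $c$ and $Q_+$ only at $c'$. The chain
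\[
\sum_{k<0}A_k+\partial Q_-=\sum_{k\ge0}A_k+\partial Q_+
\]
accumulates nowhere on $C$, so it is finite. Its boundary is $\ell_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:circle}]
Since $H^1_c(N;\Z/2)\cong H_2(N;\Z/2)=0$, the manifold $N$ has one end. So $C$ is a decreasing intersection of continua $\overline{\Pi(N')}$, where $N'$ runs through a basis of connected neighborhoods of the end. Thus $C$ is a continuum, and it is nondegenerate as it maps onto $S$. By Lemma \ref{l:separate}, each pair of its points separates it. Apply (Q1).
\end{proof}

\begin{lemma}\label{l:cross}
Let $c_1,c_2,c_3,c_4$ be distinct points of $C$ in cyclic order. Let $A$ be a band from $c_1$ to $c_3$ and $A'$ a band from $c_2$ to $c_4$, in the same triangulation. Then $|A|\cap|A'|$ contains a loop which is essential in $N$.
\end{lemma}

\begin{proof}
Write $A=\partial Q$. By Lemma \ref{l:separate} we may assume $\chi(c_2)=1$ and $\chi(c_4)=0$. Let $B$ be the sum of the triangles of $A'$ that lie in $|Q|$. It differs from $\sum_{k<0}A'_k$ by a finite chain, so $\partial B$ is a finite cycle homologous to $\ell'_0$. Since $\partial A'=0$, each edge of $\partial B$ belongs to a triangle of $A'$ in $|Q|$ and to a triangle of $A'$ not in $|Q|$. It therefore lies in $|A'|$ and in the frontier $|A|$ of $|Q|$.
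\end{proof}

\subsection{Filling the circle}
We now take convex hulls and collapse their intersections. This is the construction that Frankel and Landry \cite{FL} apply to the universal circle of a flow. We prove what we need of it. Identify $C$ with the boundary of the closed unit disc $\DD\subset\R^2$.

\begin{lemma}\label{l:hulls}
The convex hulls of the nonempty fibers $C^+_a$ partition $\DD$. The same holds for the fibers $C^-_b$.
\end{lemma}

\begin{proof}
If $C^+_a$ and $C^+_{a'}$ were linked for some $a\ne a'$, bands in disjoint sets $N_\eps(a)$ and $N_\eps(a')$ would contradict Lemma \ref{l:cross}. So the hulls are disjoint.

Suppose $w\in\DD$ lies in none of them; then $w\notin C$. Let $u\colon C\to T^+$ be the projection. For each $a\in u(C)$ there is $v_a\in\R^2$ with $\langle v_a,c-w\rangle>0$ for all $c\in C^+_a$. By compactness this inequality persists on nearby fibers. A partition of unity gives a continuous map $v\colon u(C)\to\R^2\setminus\{0\}$ with $\langle v(u(c)),c-w\rangle>0$ for all $c\in C$. So $v\circ u$ has winding number one. This is impossible, as $u(C)$ is a dendrite and hence contractible.
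\end{proof}

\begin{proof}[Proof of Theorem \ref{t:plane}]
Define $H\colon\DD\to T^-\times T^+$ by $H(w)=(b,a)$ when $w$ lies in the hulls of $C^-_b$ and $C^+_a$. Each point of a hull is a convex combination of three points of the fiber, so the graph of $H$ is closed and $H$ is continuous. It is the identity on $C$, and its fibers are compact and convex. Two hulls meet exactly when the fibers meet or are linked. Hence $H(\DD)=P\cup C$, and this set is compact.

Decompose $S^2=\R^2\cup\{\infty\}$ into the fibers of $H$ and the points outside $\DD$. The decomposition is upper semicontinuous, so the quotient is a sphere by (Q2). It contains $C$ as a Jordan curve. The complement of this curve is the disjoint union of two open sets, namely $P$ and the connected set $S^2\setminus\DD$. By the Jordan--Schoenflies theorem, $P$ is a plane.

Let $z=(b,a)\in P$ and $\eps>0$. Applying Lemma \ref{l:cross} to bands in $N_\eps(b)$ and $N_\eps(a)$, we find an essential loop in $N_\eps(z)$. In particular $z\in\overline{\Pi(X)}\setminus C=\Pi(X)$, and the points $p^\pm=\eb^\pm(z)$ are distinct.

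The loop lifts to a bi-infinite path in $X_\eps(z)$, invariant under a nontrivial power of $F$. Its closure in $X\cup S$ is a continuum that comes within $\eps$ of both $p^-$ and $p^+$. Each point of the path is within distance $R$ of a geodesic whose endpoints are $\eps$-close to $p^\pm$. A Hausdorff limit as $\eps\to0$ is therefore a continuum in $\Pi^{-1}(z)\cup\{p^-,p^+\}$ containing $p^-$ and $p^+$. Let $K$ be a minimal subcontinuum containing these two points.

The required set is $K\setminus\{p^-,p^+\}$, and we only have to check that it is connected. Otherwise $K$ is the union of two proper closed subsets meeting exactly in $\{p^-,p^+\}$. By minimality, each of them splits into two disjoint closed sets containing $p^-$ and $p^+$ respectively. Then so does $K$, which is absurd.
\end{proof}

\section{Proof of Theorem \ref{thmA}}\label{s:A}

\subsection{The flow}
Let $G_t$ be the geodesic flow on $T^1X$, and let $v_\pm\in S$ be the endpoints of the geodesic tangent to $v$. Put
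\[
\widetilde M'=\{(z,v)\in P\times T^1X:\ v_\pm=\eb^\pm(z)\},\qquad \widetilde\phi_t(z,v)=(z,G_tv).
\]
By Theorem \ref{t:plane}, $\delta$ is positive on $P$, and $P\cap\{\delta\ge\eps\}$ is compact for every $\eps>0$. So $(\eb^-,\eb^+)$ is a proper map from $P$ to the space of oriented geodesics, over which $T^1X$ is a trivial $\R$-bundle. Hence $\widetilde M'\cong P\times\R\cong\R^3$, and the equivariant projection $\widetilde M'\to T^1X$ is proper. It follows that $\Gamma$ acts freely, properly and cocompactly on $\widetilde M'$.

The quotient $M'$ is a closed 3-manifold, irreducible because it is covered by $\R^3$. Sending $(z,v)$ to the base point of $v$ induces a homotopy equivalence $M'\to M$. By (Q3) it is homotopic to a homeomorphism, which we use to identify $\widetilde M'$ equivariantly with $X$. We obtain a flow $\phi$ on $M$ without fixed points. It is quasi-geodesic, since $(z,v)$ is at bounded distance from the base point of $v$.

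We show that $\phi$ is expansive, and hence pseudo-Anosov by (Q4). (Expansivity is used for the same purpose in \cite{BFM}.) For $v\in T^1X$, let $V^\pm(v)\ni v_\pm$ be the two open discs of $S$ bounded by the plane orthogonal to $v$. By cocompactness there is $\eta>0$, smaller than the injectivity radius of $M$, such that
\[
d\big((z,v),(z',v')\big)<\eta\quad\Longrightarrow\quad \eb^\pm(z')\in V^\pm(v).
\]
Suppose that two orbits, one of them reparametrized, stay $\eta$-close for all time. Then so do suitable lifts, starting at $(z,v)$ and $(z',v')$. The segment between the lifts at time $t$ projects to a path in $P$ from $z$ to $z'$, whose image under $\eb^+$ lies in $V^+(G_tv)$. This disc shrinks to a point as $t\to+\infty$. By \eqref{eq:diam}, $z$ and $z'$ have the same coordinate in $T^+$. Letting $t\to-\infty$ gives the same conclusion in $T^-$. So $z=z'$ and $v'=G_tv$ for some $t$. By uniform continuity of $(z,v)\mapsto v$, this $t$ is as small as we wish when $\eta$ is small.

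\subsection{The semiconjugacy}
The set $\widetilde Y=\Pi^{-1}(P)=\Pi^{-1}(P\cup C)\subset X$ is closed and invariant under $\Gamma$ and $F$. Let $Y=\widetilde Y/\Gamma$.

We match the time parameters by the usual averaging, as in \cite{Gr}. Let $\sigma_0(x)$ be the unit vector tangent to the geodesic from $e^-(x)$ to $e^+(x)$ at its point nearest to $x$. Write $\sigma_0(F^kx)=G_{t_k(x)}\sigma_0(x)$. The functions $t_k$ are continuous and $\Gamma$-invariant, and $t_{k+1}=t_1+t_k\circ F$. By \eqref{eq:QG}, $|t_k|\to\infty$ uniformly. Since $t_1$ is bounded and $t_k\to+\infty$ pointwise, there is $n$ with $t_n>0$ everywhere. Put
\[
\sigma(x)=G_{s(x)}\sigma_0(x),\qquad s=\frac1n\sum_{k=0}^{n-1}t_k .
\]
Then $\sigma(Fx)=G_{\tau(x)}\sigma(x)$, where $\tau=s\circ F+t_1-s=t_n/n>0$.

Define $\widetilde h\colon\widetilde Y\to\widetilde M'=X$ by $\widetilde h(x)=(\Pi(x),\sigma(x))$. This map is continuous and equivariant, and $\widetilde h(Fx)=\widetilde\phi_{\tau(x)}\widetilde h(x)$. It descends to $h\colon Y\to M$, which is homotopic to the inclusion along geodesics. The preimage under $\widetilde h$ of the orbit over $z\in P$ is $\Pi^{-1}(z)$. The connected subset given by Theorem \ref{t:plane} has connected image, unbounded in both directions, so it maps onto the orbit. In particular $h$ is onto. This proves Theorem \ref{thmA}. \qed

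\begin{remark}\label{r:flows}
Suppose $f$ is the time-one map of a flow $\psi$. Then $\Pi$ is constant on the lifted flow lines, so $Y$ is $\psi$-invariant. Define $t_k$ for all real $k$ and take $s=\frac1n\int_0^nt_k\,dk$. Along each flow line, $\sigma$ then moves forward with speed $t_n/n>0$. So $\widetilde h$ maps each flow line in $\widetilde Y$ homeomorphically onto a flow line of $\widetilde\phi$, preserving orientation. This recovers \cite[Theorem 1.1]{FL}.
\end{remark}

\section{Proof of Theorem \ref{thmB}}\label{s:B}

\subsection{Stability}
Let $f'$ be a homeomorphism $C^0$-close to $f$. We mark the objects attached to it with primes. A \emph{mixed orbit} is a sequence $\mathbf x=(x_n)_{n\ge0}$ with $x_{n+1}\in[Fx_n,F'x_n]$. Given $n_0$, if $f'$ is close enough to $f$, any $n_0$ consecutive terms of a mixed orbit stay within distance $1$ of an $F$-orbit. In $X$, a sequence whose sufficiently long pieces are quasi-geodesics with fixed constants is a quasi-geodesic with controlled constants \cite[Chapter 3]{CDP}. So mixed orbits are quasi-geodesics, uniformly for $f'$ near $f$. In particular $f'$ is quasi-geodesic.

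Let $E_n(\mathbf x)\subset S$ be the set of limits of the mixed orbits that agree with $\mathbf x$ up to time $n$. Its diameter tends to $0$ as $n\to\infty$, uniformly for $x_0$ in a compact set. Since $\pi^+F=\pi^+$, the segments $[Fx_m,x_{m+1}]$ project to consecutive paths in $T^+$. For $m\ge n$ their images under $e^+$ lie in $E_n(\mathbf x)$. By \eqref{eq:diam}, the sequence $\pi^+(x_n)$ converges to a point $\theta(\mathbf x)$ lying over $\lim x_n$, and
\begin{equation}\label{eq:mixed}
\rho^+\big(\pi^+(x_n),\theta(\mathbf x)\big)\le\diam E_n(\mathbf x).
\end{equation}
Thus $\theta^+(x)=\lim\pi^+(F'^nx)$ defines a continuous equivariant map $X\to T^+$ with $\eb^+\theta^+=e'^+$. By \eqref{eq:diam}, it induces a $1$-Lipschitz map $\Theta^+\colon T'^+\to T^+$. Exchanging the roles of $f$ and $f'$ gives $\Theta'^+\colon T^+\to T'^+$, and
\[
\Theta^+\Theta'^+(\pi^+x)=\lim_n\theta^+(F^nx)=\pi^+x .
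\]
The last equality is \eqref{eq:mixed} for the mixed orbit that follows $F$ for $n$ steps and $F'$ afterwards. By symmetry, $\Theta^+$ and $\Theta'^+$ are inverse isometries. The same construction for $F^{-1}$ and $F'^{-1}$ gives $\Theta^-$. So $\Theta=\Theta^-\times\Theta^+$ is an equivariant isometry which respects the maps to $S$.

It remains to compare the circles. The set $E_0(\mathbf x)$ depends only on $x=x_0$; call it $E(x)$. If $f'$ is close enough to $f$, then, seen from any point within $R$ of $x$, the set $E(x)$ is within $45^\circ$ of $e^+(x)$. Indeed, by equivariance we may take $x$ in a compact set, where mixed orbits converge uniformly and follow the $F$-orbit for a long time.

Given $c\in C$, take $y_k\in X$ with $\Pi(y_k)\to c$. Moving $y_k$ along its orbit, we may assume that it is within $R$ of the point $w_k$ of its geodesic nearest to the origin. Seen from $w_k$, the set $E(y_k)$ makes an angle of at least $45^\circ$ with the direction of the origin. As $w_k$ tends to infinity, $\diam E(y_k)\to0$. The same holds in backward time. By \eqref{eq:mixed} with $n=0$, we get $\Theta\Pi'(y_k)\to c$. So $C\subset\Theta(C')$, and equality holds because both are circles. Hence $\Theta(P')=P$, and the construction of \S\ref{s:A} yields the same flow for $f$ and $f'$. This proves (i).

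\subsection{Time-one maps}
Let $f=\psi_1$, with $\psi$ quasi-geodesic and pseudo-Anosov. We use standard properties of such flows, for which see \cite{BM}. The space $\cO$ of lifted orbits is a plane with two transverse singular foliations. Since $M$ is atoroidal, $\psi$ is transitive \cite{Mos}, and so every stable or unstable leaf is dense in $M$.

The map $e^+$ is constant on stable leaves. It is nonconstant on every unstable arc $I\subset\cO$. Otherwise, as every stable leaf has a translate that meets $I$, the nondegenerate connected set $e^+(X)$ would be countable. The symmetric statements hold for $e^-$.

We claim that $\Pi$ is injective on $\cO$. A point $x\in\cO$ has arbitrarily small polygonal neighborhoods whose sides lie alternately on nonsingular stable and unstable leaves, each side crossing one prong at $x$. Such a polygon is an intersection of half-planes bounded by those leaves. So any $y\ne x$ is separated from $x$ by a leaf, say a stable one, that crosses a prong at $x$. Every path from $x$ to $y$ then meets all the stable leaves through some arc $I$ of that prong. Hence $\rho^+(x,y)\ge\diam e^+(I)>0$, which proves the claim.

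By (E3), the injection $\Pi\colon\cO\to\{\delta>0\}$ is proper, so it is a homeomorphism onto $\Pi(X)$. The plane $P$ is closed in the plane $\Pi(X)$, and open by invariance of domain. So $P=\Pi(X)$ and $Y=M$. The map $\widetilde h$ of Remark \ref{r:flows} is then a bijection, and $h$ is the required orbit equivalence. This proves (ii). \qed

\section{Consequences and some problems}\label{s:problems}

\begin{proof}[Proof of Corollary \ref{corC}]
The equivalence follows from Theorem \ref{thmA} in one direction and from taking time-one maps in the other. The Weeks manifold has no quasi-geodesic flow \cite{Cal}. Finally, $\phi^f$ has uncountably many disjoint nonempty compact invariant sets (see \cite[\S5.6]{GMP}). Their preimages under $h$ are disjoint, compact and $f$-invariant. Each has dimension at least one, because its lift contains a nondegenerate connected set.
\end{proof}

The connected sets in Theorem \ref{thmA} lie at finite Hausdorff distance from orbits of $F$. If $f$ has positive escape rate with respect to a uniform $\R$-covered foliation, they therefore meet every lifted leaf in a nonempty compact set. This is the conclusion of \cite[Theorem C]{GMP}.

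Theorem \ref{thmB} gives a surjection from the components of the space of quasi-geodesic homeomorphisms to the quasi-geodesic pseudo-Anosov flows, taken up to orbit equivalence homotopic to the identity. We do not know whether it is injective.

\begin{question}
Can every quasi-geodesic homeomorphism $f$ be joined to the time-one map of $\phi^f$ through quasi-geodesic homeomorphisms?
\end{question}

Frankel and Landry suggest a different form of uniqueness, which Theorem \ref{thmB} does not settle. In our setting it reads as follows.

\begin{question}
Up to orbit equivalence, is $\phi^f$ the only quasi-geodesic pseudo-Anosov flow that admits a semiconjugacy as in Theorem \ref{thmA} from some compact $f$-invariant set?
\end{question}

\end{document}
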